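\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs,esint}
\usepackage[margin=2.7cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\X}{\mathsf X}
\newcommand{\oX}{\overline{\mathsf X}}
\newcommand{\PP}{\mathsf P}
\newcommand{\Sp}{\mathsf S}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\F}{\mathscr F}
\newcommand{\Bp}{\mathscr B^{+}}
\newcommand{\Cc}{\mathscr C_c^\infty}
\newcommand{\Leb}{\mathscr L^d}
\newcommand{\V}{\mathcal V}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{Variance transfer at all scales, with optimal averaging,\\ and the surface law for Coulomb gases}
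\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}
{\bf Abstract.} Lachi\`eze-Rey proved that a variance bound for one smooth linear statistic of an $N$-particle system passes to the number variance in balls. His result covers radii $R\leqslant N^b$ with $b<1/(d(d+2))$, and averages the center of the ball over a window of size at least $R^{d+2}$. We prove the transfer at every scale up to the size of the system, with a window of size $R$, for kernels of any Fourier regularity. In dimension $d\geqslant2$ we also find the optimal bound for balls and every smaller window. It shows that a window of order $R$ is necessary, and that the transfer principle without averaging is false.

We apply this to Coulomb gases at any temperature, by way of an exponential moment bound on the electric potential. In dimension $3$ the number variance in balls is $O(R^2)$, with no logarithmic correction, and in dimension $2$ it is $O(R)$. This holds at all scales: for every ball in the periodic gas and in stationary limit points, and after local averaging in the bulk of the confined gas. Stationary limit points in dimension $4$ are hyperuniform. For Girko matrices, the averaged number variance is $O(N^\varepsilon R)$ at all scales, edge included.
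\end{quote}

\noindent{\bf Keywords:} point processes, hyperuniformity, number variance, Coulomb gases, random matrices.

\noindent{\bf MSC classification:} 60G55, 82B05, 60B20, 60G57, 42B25.

\tableofcontents

\section{Introduction}

Let $\X$ be a random configuration of points in $\R^d$, identified with the sum of its Dirac masses. We study its linear statistics $\X(f)=\sum_{x\in\X}f(x)$ when the kernel is dilated and translated, and write
\[
f_R=f(\cdot/R),\qquad \tau_xf=f(\cdot-x),\qquad B_R=B(0,R).
\]
Distances are microscopic, so a system $\X_N$ of $N$ particles has diameter of order $N^{1/d}$.

\subsection{Hyperuniformity}

For a Poisson process, the number variance $\Var(\X(B_R))$ is proportional to $R^d$. A system is \emph{hyperuniform} if this variance is $o(R^d)$ \cite{TS}. By Beck's theorem \cite{Beck}, it cannot be $o(R^{d-1})$ for a non-trivial stationary point process. We call the optimal bound $O(R^{d-1})$ the \emph{surface law}. Martin and Yalcin \cite{MY} derived it for Coulomb systems under assumptions on the decay of correlations, and it is also expected for non-Hermitian random matrices. In both cases, the sharpest available methods \cite{BBNY,Serfaty,CES} require a smooth kernel.

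\subsection{The transfer principle}

Suppose that for one compactly supported kernel $f\geqslant0$, all $x$ in the bulk and all scales $s\in[1,R]$,
\begin{equation}\label{eq:H}
\E\Big[\Big(\X(\tau_xf_s)-\int f_s\Big)^2\Big]\leqslant C_0s^{d-\alpha}.
\end{equation}
Let $\varphi$ be a kernel with $|\hat\varphi(\xi)|=O(|\xi|^{-(d+\gamma)/2})$; the ball indicator has $\gamma=1$. The main theorem of Lachi\`eze-Rey \cite[Theorem 2.1]{LR} bounds the average of $\Var(\X_N(\tau_x\varphi_R))$, over $x$ in a window of size $L$, by a multiple of
\[
V_{\alpha,\gamma}(R):=R^{d-\min(\alpha,\gamma)}\ln(2+R)^{{\bf 1}\{\alpha=\gamma\}}.
\]
It requires $\gamma\leqslant1$ and $L\geqslant R^{d+2}$. As the window has to fit in the system, $R$ stays below $N^{1/8}$ in the plane and below $N^{1/15}$ in space. Both the range of scales and the averaging are attributed in \cite{LR} to the method of proof. We determine how far each can be removed.

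\begin{itemize}
\item The restriction on scales disappears. The same rate holds for every $\gamma>0$ as soon as $L$ is at least a fixed fraction of $R$, hence up to $R\asymp N^{1/d}$ (Theorem \ref{thm:main}).
\item The averaging cannot be reduced further. For $d\geqslant 2$, $\alpha>0$ and $1\leqslant L\leqslant R$, the best bound on the averaged number variance implied by \eqref{eq:H} is of order
\begin{equation}\label{eq:W}
W_\alpha(R,L):=(R/L)^{2d-2}\,V_{\alpha,1}(L)
\end{equation}
(Theorem \ref{thm:window}). In particular, an individual ball may have number variance of order $R^{2d-2}$, however large $\alpha$ is.
\item The transfer takes the form of an inequality with a sum over dyadic scales. When the sum converges, no logarithm appears at $\alpha=\gamma$.
\end{itemize}

\subsection{Applications to random matrices and Gibbs measures}

For the planar Coulomb gas, Lebl\'e \cite{Leble} bounded the number variance of each disk in the bulk by $CR^2\ln(R)^{-0.6}$. Starting from Serfaty's estimates \cite{Serfaty}, the paper \cite{LR} obtains $O(R)$ in dimension $2$ and $O(R^2\ln R)$ in dimension $3$. These bounds hold for stationary limit points, and for finite systems under the restrictions described above. The recent preprint \cite{BL} concerns the existence of a fluid phase in the plane; our results hold at every temperature and do not use it.

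We prove the surface law for balls in dimensions $2$ and $3$ at all scales (Theorems \ref{thm:coul} and \ref{thm:coul-inf}). In particular we remove the logarithm in dimension $3$. The bound needs no averaging for the gas on a torus, a case left open in \cite{LR}, or for stationary limit points. We also prove that stationary limit points are hyperuniform in dimension $4$.

For Girko matrices, Cipolloni, Erd\H os and Kolupaiev \cite{CEK} obtained a bound $R^{2-c}$ for individual domains, with a small $c>0$. The averaged bound $R^{1+o(1)}$ of \cite{LR} holds at mesoscopic scales below $N^{1/8}$. We obtain the averaged bound $N^\varepsilon R$ for all $1\leqslant R\leqslant N^{1/2}$ (Theorem \ref{thm:girko}).

We do not prove the surface law for an individual ball in the confined gas or for Girko matrices. By Theorem \ref{thm:window}, it cannot follow from \eqref{eq:H} alone.

\subsection{Proof ideas and plan}

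The proof in \cite{LR} periodizes a piece of the system, which creates boundary errors. We instead expand $\varphi_R$ on the dyadic dilates of $f$, with coefficients that have compact support and vanishing moments. This is a local reproducing formula in the spirit of Rychkov \cite{Rychkov}. Plancherel's identity can then be used locally, with no boundary term and no stationarity. The examples showing optimality use clusters of points with matching moments, as in \cite{GJT}, biased by a wave that focuses on the averaging window.

For Coulomb gases we control linear statistics through the electric potential, as Cohen and Hern\'andez \cite{CH} do; see \cite{LM} for the physical background and \cite{LLZ} for the maximum of the planar potential. In \cite{CH}, resampling one particle gives a bound on the global $L^1$ norm of the potential. We combine a version of that identity with a maximum principle, and obtain exponential moments at every point of the bulk. Maximum principles have been used for Coulomb systems by Lieb (see \cite{RS}) and by Thoma \cite{Thoma2}. In dimension $3$, the resulting $L^2$ bound makes the sum over scales converge.

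Section \ref{sec:main} states the transfer theorems. Sections \ref{sec:girko} and \ref{sec:gibbs} treat random matrices and Coulomb gases. Section \ref{sec:proofs} contains the general inequality and the proofs for Section \ref{sec:main}.

\section{Transfer principle for particle systems}\label{sec:main}

Let $\X$ be a random locally finite non-negative measure on $\R^d$. Let $m$ be a deterministic one, and set $\oX=\X-m$. Unless stated otherwise, $m$ is Lebesgue measure $\Leb$. We write $|A|=\Leb(A)$, $\fint_A=|A|^{-1}\int_A$, and
\[
\V_A(u):=\fint_A\E\big[\,\oX(\tau_xu)^2\big]\,dx .
\]
This quantity dominates $\fint_A\Var(\X(\tau_xu))\,dx$, with equality when $m=\E\X$.

Let $\Bp$ be the class of bounded Borel functions $f\geqslant0$ that vanish outside $B_1$ and have $\int f>0$. For $\gamma>0$, let $\F_\gamma$ be the class of real integrable Borel functions $\varphi$ that vanish outside $B_1$ and satisfy
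\[
\sup_{\xi\in\R^d}(1+|\xi|)^{(d+\gamma)/2}|\hat\varphi(\xi)|<\infty,\qquad \hat\varphi(\xi)=\int e^{-i\xi\cdot x}\varphi(x)\,dx.
\]
Such functions are square integrable but need not be bounded. The formula
\begin{equation}\label{eq:bessel}
\widehat{1_{B_R}}(\xi)=(2\pi R/|\xi|)^{d/2}J_{d/2}(R|\xi|)
\end{equation}
gives $1_{B_1}\in\F_1$. The positive constants $c,C$ may change from line to line. They never depend on scales, centers or the number of particles.

\subsection{Non-asymptotic result}

\begin{theorem}\label{thm:main}
Let $d\geqslant1$, $f\in\Bp$, $\gamma>0$, $\varphi\in\F_\gamma$ and $\theta\in(0,1]$. Let $1\leqslant r\leqslant\theta R\leqslant L$ and $x_0\in\R^d$, and put
\[
D=B\big(x_0,L+(1+5\theta)R\big),\qquad I=\{r,2r,4r,\dots\}\cap[r,\theta R].
\]
Assume that $m(B(x,r))\leqslant C_0r^d$ for $x\in D$. Then
\begin{equation}\label{eq:main}
\V_{B(x_0,L)}(\varphi_R)\leqslant CR^{d-\gamma}\Big(r^{d+\gamma}+\sum_{s\in I}s^{\gamma-d}\,\V_D(f_s)\Big),
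\end{equation}
where $C$ depends only on $d,f,\gamma,\varphi,\theta,C_0$. In particular, if $\alpha\geqslant0$ and $\V_D(f_s)\leqslant C_0s^{d-\alpha}$ for $s\in I$, then, with $C$ depending also on $\alpha$,
\begin{equation}\label{eq:main2}
\V_{B(x_0,L)}(\varphi_R)\leqslant C\big(V_{\alpha,\gamma}(R)+r^{d+\gamma}R^{d-\gamma}\big).
\end{equation}
\end{theorem}

The basic case is $r=\theta=1$ and $L=R$. If \eqref{eq:H} holds for $x\in B(x_0,7R)$ and $s\in[1,R]$, then
\[
\fint_{B(x_0,R)}\Var\big(\X(B(x,R))\big)\,dx\leqslant CV_{\alpha,1}(R).
\]
There is no upper limit on $R$. Taking $\theta$ small allows balls that occupy any fixed proportion, less than one, of a spherical bulk. Taking $r=N^\varepsilon$ covers the situation of \cite[Theorem 2.1(ii)]{LR}, where \eqref{eq:H} is unavailable at microscopic scales.

\subsection{The optimal averaging window}

\begin{theorem}\label{thm:window}
Let $d\geqslant2$, $\alpha>0$ and $1\leqslant L\leqslant R$. Let $W_\alpha$ be as in \eqref{eq:W}.
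\begin{itemize}
\item[(i)] Let $f\in\Bp$, and assume \eqref{eq:H} for $x\in B(x_0,7R)$ and $s\in[1,R]$. Then
\[
\V_{B(x_0,L)}(1_{B_R})\leqslant C\,W_\alpha(R,L),\qquad C=C(d,\alpha,f,C_0).
\]
\item[(ii)] There is a simple point process $\X$, depending on $R$ and $L$, with $\E\X=\Leb$ and the following properties. For each $f\in\Cc(B_1)$, \eqref{eq:H} holds for all $x\in\R^d$ and $s\geqslant1$, with $C_0=C_0(d,\alpha,f)$. Moreover
\[
\fint_{B_L}\Var\big(\X(B(x,R))\big)\,dx\geqslant c\,W_\alpha(R,L),\qquad c=c(d,\alpha)>0.
\]
\end{itemize}
\end{theorem}

The ratio $W_\alpha(R,L)/V_{\alpha,1}(R)$ tends to infinity with $R/L$. So \eqref{eq:H} implies the rate $V_{\alpha,1}(R)$ if and only if $R/L$ stays bounded. For $L=1$, part (ii) gives a ball with number variance at least $cR^{2d-2}$.

\subsection{Asymptotic result and periodic systems}

\begin{theorem}\label{thm:asymp}
Let $f\in\Bp$, $\alpha\geqslant0$ and $R_N\to\infty$. Suppose that $\X_N$ satisfies \eqref{eq:H} for $|x|\leqslant R_N$ and $s\in[1,R_N]$. Let $\PP$ be a limit point of $(\X_N)$, in law for the vague topology. Then for $\gamma>0$, $\varphi\in\F_\gamma$ and $L\geqslant R\geqslant1$,
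\[
\sup_{x_0\in\R^d}\fint_{B(x_0,L)}\Var\big(\PP(\tau_x\varphi_R)\big)\,dx\leqslant CV_{\alpha,\gamma}(R).
\]
\end{theorem}

The corresponding result \cite[Theorem 2.2]{LR} needs $L\geqslant R^{d+2+\min(\alpha,\gamma)}$ and a bounded, almost everywhere continuous kernel.

For a stationary process the integrand does not depend on $x$, so Theorems \ref{thm:main} and \ref{thm:asymp} give bounds at each center. This includes translation invariant processes on a torus, which we always extend periodically to $\R^d$.

\section{Application to Girko random matrices}\label{sec:girko}

Let $\X_N\subset\mathbb C\simeq\R^2$ be the spectrum of an $N\times N$ matrix with i.i.d.\ real or complex entries. Their law is fixed and centered, with $\E|Y_{11}|^2=1$ and all moments finite. We assume that it has a density, on $\R$ or $\mathbb C$ respectively, that belongs to $L^{1+a}$ for some $a>0$. In this section $m=\pi^{-1}1_{B_{\sqrt N}}\mathscr L^2$.

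\begin{theorem}\label{thm:girko}
Let $\varepsilon,\gamma>0$ and $\varphi\in\F_\gamma$. For all $1\leqslant R\leqslant\sqrt N$ and $|x_0|\leqslant2\sqrt N$,
\[
\V_{B(x_0,R)}(\varphi_R)\leqslant CN^\varepsilon V_{2,\gamma}(R).
\]
In particular $\fint_{B(x_0,R)}\Var(\X_N(B(x,R)))\,dx\leqslant CN^\varepsilon R$.
\end{theorem}

\begin{proof}
We use the local circular law, which goes back to \cite{BYY}, in the version of \cite[Section 2]{AEK} that includes the edge. In our scaling it gives, for $f\in\Cc(B_1)$ and all $\varepsilon,p>0$,
\[
\mathbf P\big(|\oX_N(\tau_xf_s)|>N^{\varepsilon/2}\big)\leqslant CN^{-p},\qquad |x|\leqslant9\sqrt N,\quad 1\leqslant s\leqslant\sqrt N .
\]
Since $|\oX_N(\tau_xf_s)|\leqslant CN$, the second moment is at most $CN^\varepsilon$. Take $f\in\Cc(B_1)\cap\Bp$ and apply \eqref{eq:main} with $r=\theta=1$ and $L=R$.
\end{proof}

The input used in \cite{LR} is the mesoscopic estimate of \cite{CES}, which concerns complex entries and the bulk, and needs no density. It can also be inserted in \eqref{eq:main2}, with $r=N^\varepsilon$.

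\section{Applications to Gibbs measures}\label{sec:gibbs}

Let $d\geqslant2$. Put $\psi(x)=-\ln|x|$ if $d=2$ and $\psi(x)=|x|^{2-d}$ otherwise, and define $c_d$ by $-\Delta\psi=c_d\delta_0$. The Coulomb gas $\X_N=\{x_1,\dots,x_N\}$ has density proportional to $e^{-\beta H}$, where
\[
H=\sum_{i<j}g(x_i-x_j)+\sum_iQ(x_i).
\]
We consider two models.
\begin{itemize}
\item \emph{The confined gas} lives on $\R^d$, with $g=\psi$ and $Q(x)=\frac{c_d}{2d}|x|^2$. Its droplet is the ball $B_\rho$ of volume $N$.
\item \emph{The periodic gas} lives on $\R^d/\lambda\Z^d$, where $\lambda^d=N$, with $Q=0$ and $-\Delta g=c_d(\delta_0-1/N)$. We extend $g$ and $\X_N$ periodically to $\R^d$. By scaling from the unit torus, the additive constant in $g$ can be chosen so that $g=\psi+O(1)$ on $[-\lambda/2,\lambda/2]^d$, uniformly in $N$.
\end{itemize}
Fix $\beta^*>0$. All constants in this section are uniform in $N\geqslant2$ and $\beta\geqslant\beta^*$. The \emph{bulk} $\Sigma_N$ is $\R^d$ for the periodic gas. For the confined gas it is
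\[
\Sigma_N=\{x:|x|\leqslant\rho-K\sqrt{\ln N}\},
\]
where $K=K(d,\beta^*)$ is a sufficiently large constant.

\subsection{Number variance for Coulomb gases}

\begin{theorem}[Finite systems]\label{thm:coul}
Let $d=2$ and $\gamma\in(0,2)$, or $d=3$ and $\gamma\in(0,1]$. Let $\varphi\in\F_\gamma$.
\begin{itemize}
\item[(i)] For the periodic gas, $\Var(\X_N(\tau_x\varphi_R))\leqslant CR^{d-\gamma}$ for all $x$ and all $R\geqslant1$. In particular
\[
\Var\big(\X_N(B(x,R))\big)\leqslant CR^{d-1}.
\]
\item[(ii)] For the confined gas, fix $\theta\in(0,1]$. If $1\leqslant\theta R\leqslant L$ and $B(x_0,L+(1+6\theta)R)\subset\Sigma_N$, then
\[
\V_{B(x_0,L)}(\varphi_R)\leqslant CR^{d-\gamma}.
\]
\end{itemize}
\end{theorem}

By an \emph{infinite volume Coulomb gas} we mean a limit point in law of the periodic gas, or of the confined gas recentered at points $z_N$ with $B(z_N,t_N)\subset\Sigma_N$ for some deterministic $t_N\to\infty$. The $z_N$ may be random, independent of the gas. Limit points exist because the intensity is bounded (Lemma \ref{lem:density}) for fixed $\beta$. Those of the periodic gas are stationary.

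A stationary, locally square integrable $\PP$ has a spectral measure $\Sp$, see \cite{DVJ}. It satisfies $\sup_\xi\Sp(B(\xi,1))<\infty$, and $\Var(\PP(u))=\int|\hat u|^2d\Sp$ for bounded $u$ with compact support.

\begin{theorem}[Infinite volume]\label{thm:coul-inf}
Let $\PP$ be an infinite volume Coulomb gas.
\begin{itemize}
\item[(i)] For $d,\gamma,\varphi$ as in Theorem \ref{thm:coul}, all $x_0$ and all $L\geqslant R\geqslant1$,
\[
\fint_{B(x_0,L)}\Var(\PP(\tau_x\varphi_R))\,dx\leqslant CR^{d-\gamma}.
\]
If $\PP$ is stationary and $d\in\{2,3\}$, then $\Var(\PP(B_R))=O(R^{d-1})$.
\item[(ii)] If $\PP$ is stationary and $d\geqslant3$, then $\int_{B_1}|\xi|^{-4}\,\Sp(d\xi)<\infty$. For $d=4$, $\Var(\PP(B_R))=o(R^4)$.
\end{itemize}
\end{theorem}

\subsection{Exponential moments of the potential}

Write $\X=\X_N$ and $\eta=|B_1|^{-1}1_{B_1}$. Define the potential, its local average, and the potential felt by a particle $p\in\X$:
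\[
h=Q+\sum_{i=1}^Ng(\cdot-x_i),\qquad \tilde h=h*\eta,\qquad h_p=h-g(\cdot-p).
\]
Almost surely each $h_p$ is smooth near $p$. In both models we have, on $\R^d$,
\begin{equation}\label{eq:poisson}
\Delta h=-c_d\,\oX,\qquad \Delta h_p\leqslant c_d .
\end{equation}
With $\ell(t)=1+{\bf 1}\{d=2\}\ln(1+t)$, we also have
\begin{equation}\label{eq:g}
\int_{B_2}|g|\leqslant C,\qquad g(z)\geqslant-C-\ell(|z|).
\end{equation}

\begin{proposition}\label{prop:pot}
Let $d\geqslant2$ and $\kappa^*=\beta^*/(1+2^d)$. For $x\in\Sigma_N$ and $y\in\R^d$,
\[
\E\exp\Big(\kappa^*\big[\tilde h(x)-\tilde h(y)-\ell(|x-y|)\big]\Big)\leqslant C.
\]
Consequently, for $x,y\in\Sigma_N$,
\begin{equation}\label{eq:pot2}
\E\big[(\tilde h(x)-\tilde h(y))^2\big]\leqslant C\,\ell(|x-y|)^2 .
\end{equation}
\end{proposition}

The proof uses three lemmas. Let $\varrho(y)=NZ^{-1}\int e^{-\beta H(y,x_2,\dots,x_N)}dx_2\cdots dx_N$ be the intensity, where $Z$ is the partition function. The first lemma is due to Thoma \cite{Thoma1,Thoma2}. We include a short proof by his isotropic averaging method.

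\begin{lemma}\label{lem:density}
We have $\varrho\leqslant e^{C\beta}$ on $\R^d$.
\end{lemma}

\begin{proof}
For the periodic gas $\varrho=1$, so consider the confined gas. Let $\varrho_k$ be its $k$-point function, with $\varrho_k=0$ for $k>N$, and let $M_k=\sup_x\E[\X(B(x,1))^k]<\infty$. Choose $t=t(d)$ so large that $\sup_z\fint_{B(z,t)}\psi=\fint_{B_t}\psi<\inf_{B_2}\psi$.

Take particles $y_1,\dots,y_k\in B(x,1)$ and displace them by independent uniform vectors of $B_t$. On average, each of their mutual interactions decreases by at least a positive constant. Their interactions with the other particles do not increase on average, since $\psi$ is superharmonic. The confinement energy increases on average by $Ck$. Jensen's inequality gives
\[
\varrho_k(y_1,\dots,y_k)\leqslant e^{\beta k(C-c(k-1))}|B_t|^{-k}\,\E\big[\X(B(x,t+1))^k\big]\leqslant C^ke^{\beta k(C-c(k-1))}M_k .
\]
Integrate over $B(x,1)^k$ and use $n^k\leqslant(2k)^k+2^kn(n-1)\cdots(n-k+1)$ for integers $n\geqslant0$. For a large $k=k(d,\beta^*)$ this yields $M_k\leqslant(2k)^k+M_k/2$. Hence $M_1\leqslant C$, and the displayed bound with $k=1$ concludes.
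\end{proof}

The next identity is a localized form of the resampling identity in \cite{CH}.

\begin{lemma}\label{lem:move}
For measurable maps $G:\R^d\to[0,\infty)$ and $T:\R^d\to\R^d$,
\[
\E\sum_{p\in\X}G(p)\,e^{\beta(h_p(p)-h_p(Tp))}=\int_{\R^d}G(z)\varrho(Tz)\,dz .
\]
\end{lemma}

\begin{proof}
We have $h_{x_1}(x_1)-h_{x_1}(y)=H(x_1,x_2,\dots)-H(y,x_2,\dots)$. By exchangeability, the left side for the confined gas is $NZ^{-1}\int G(x_1)e^{-\beta H(Tx_1,x_2,\dots,x_N)}dx_1\cdots dx_N$, which is the right side. For the periodic gas, apply this computation in each period cell and sum over the cells.
\end{proof}

\begin{lemma}\label{lem:max}
Let $a>0$, and let $K$ be large enough in terms of $a$ and $d$. For every $x\in\Sigma_N$ and every configuration, there are $p\in\X$ and $z$ with $|z-p|\leqslant1$ such that
\[
\tilde h(x)\leqslant\tilde h(z)-a\ln(1+|p-x|)+C(a,d).
\]
\end{lemma}

\begin{proof}
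We construct a continuous function $w$ such that
\begin{equation}\label{eq:barrier}
w(x)=0,\qquad\Delta w\leqslant c_d,\qquad w(z)\geqslant a\ln(1+|z-x|)-C,
\end{equation}
and such that $\tilde h-w$ attains its maximum on $\R^d$. For the periodic gas, $\tilde h$ is bounded and we take $w(z)=\frac{c_d}{2d}|z-x|^2$.

For the confined gas, let $\delta=K\sqrt{\ln N}$ and $U_t=\psi*1_{B_t}$, and set
\[
w=\big[Q+U_\rho-U_\rho(0)\big]+\big[U_\delta(0)-U_\delta(\cdot-x)\big].
\]
Since $B(x,\delta)\subset B_\rho$, we have $\Delta w=c_d(1-1_{B_\rho}+1_{B(x,\delta)})\leqslant c_d$. The radial derivative of $U_t$ at radius $r$ is $-\frac{c_d}{d}\min(r,t)^dr^{1-d}$. So the first bracket vanishes on $B_\rho$, which gives $w(x)=0$, and
\[
w(z)\geqslant\frac{c_d}{2d}\Big(\dist(z,B_\rho)^2+\min(|z-x|,\delta)^2\Big).
\]
This implies the lower bound in \eqref{eq:barrier} when $|z-x|\leqslant\delta$. For other $z$, use the inequality $1+|z-x|\leqslant(1+2\rho)(1+\dist(z,B_\rho))$ and choose $K$ so that $\frac{c_d}{2d}\delta^2\geqslant a\ln(1+2\rho)$ for all $N\geqslant2$. Up to an additive constant,
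\[
\tilde h-w=\psi*\nu,\qquad\nu=\eta*\X-1_{B_\rho}+1_{B(x,\delta)} .
\]
The function $\nu$ is bounded, has compact support, and has integral $|B_\delta|>0$. If $d=2$, then $\psi*\nu\to-\infty$ at infinity. If $d\geqslant3$, then $\psi*\nu$ tends to $0$ through positive values. In both cases the maximum is attained.

By \eqref{eq:poisson}, the continuous function $\tilde h-w$ is subharmonic on $O=\{z:\dist(z,\X)>1\}$. If all its maximizers were in $O$, the strong maximum principle would make the set of maximizers both open and closed. This is impossible since $O\neq\R^d$. So some maximizer $z$ is within distance $1$ of a particle $p$. Then $\tilde h(x)\leqslant\tilde h(z)-w(z)$, and \eqref{eq:barrier} concludes.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pot}]
For each $p\in\X$, put
\[
Y_p=\fint_{B(p,2)}\big(h_p(p)-h_p\big)_+,\qquad Y'_p=\fint_{B(y,1)}\big(h_p(p)-h_p\big).
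\]
Take $p$ and $z$ from Lemma \ref{lem:max}, with $a=1+(d+1)/\kappa^*$. As $\Delta h_p\leqslant c_d$, we have $\fint_{B(p,2)}h_p\leqslant h_p(p)+C$, and therefore $\fint_{B(p,2)}(h_p-h_p(p))_+\leqslant Y_p+C$. Since $B(z,1)\subset B(p,2)$, the first part of \eqref{eq:g} gives
\[
\tilde h(z)\leqslant h_p(p)+2^dY_p+C .
\]
The second part gives
\[
\tilde h(y)\geqslant\fint_{B(y,1)}h_p-\ell(|x-y|)-\ln(1+|p-x|)-C .
\]
Hence the variable $\Xi=\tilde h(x)-\tilde h(y)-\ell(|x-y|)$ satisfies
\[
\Xi\leqslant C+Y'_p+2^dY_p-\frac{d+1}{\kappa^*}\ln(1+|p-x|).
\]
Let $\kappa=\beta/(1+2^d)\geqslant\kappa^*$ and $G=(1+|\cdot-x|)^{-d-1}$. Using convexity, and bounding one term by the sum over all particles, we get
\[
e^{\kappa\Xi}\leqslant e^{C\kappa}\sum_{p\in\X}G(p)\big(e^{\beta Y'_p}+e^{\beta Y_p}\big).
\]
By Jensen's inequality,
\[
e^{\beta Y'_p}+e^{\beta Y_p}\leqslant\fint_{B(y,1)}e^{\beta(h_p(p)-h_p(v))}dv+1+\fint_{B_2}e^{\beta(h_p(p)-h_p(p+v))}dv .
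\]
Apply Lemma \ref{lem:move} to the three terms, with $T$ a constant map, the identity and a translation respectively. With Lemma \ref{lem:density}, this gives
\[
\E e^{\kappa\Xi}\leqslant3e^{C\kappa}\,\sup\varrho\int G\leqslant e^{C'\kappa}.
\]
So $\E e^{\kappa^*\Xi}\leqslant(\E e^{\kappa\Xi})^{\kappa^*/\kappa}\leqslant C$. For $x,y\in\Sigma_N$ we may exchange $x$ and $y$, which gives \eqref{eq:pot2}.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:coul} and \ref{thm:coul-inf}}

Increase $K$ so that \eqref{eq:pot2} holds for $x,y\in\Sigma_N+B_4$. Let $\phi$ be smooth and supported in a ball $B(x,t)\subset\Sigma_N+B_4$. By \eqref{eq:poisson}, $\oX(\eta*\phi)=-c_d^{-1}\int(\tilde h-\tilde h(x))\Delta\phi$. Minkowski's inequality gives
\begin{equation}\label{eq:L1}
\E\big[\,\oX(\eta*\phi)^2\big]\leqslant C\,\ell(t)^2\,\|\Delta\phi\|_{L^1}^2 .
\end{equation}
Taking $\phi\geqslant1_{B(x,3)}$ supported in $B(x,4)$, we obtain $\E[\X(B(x,2))^2]\leqslant C$ for $x\in\Sigma_N$.

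\begin{proof}[Proof of Theorem \ref{thm:coul}]
The function $\omega=\psi-\psi*\eta$ vanishes outside $B_1$, and \eqref{eq:poisson} gives $h-\tilde h=\omega*\oX$. Since $d\leqslant3$, we have $\omega\in L^2$, so
\[
\|h-\tilde h\|_{L^2(B(x,1))}\leqslant C\big(1+\X(B(x,2))\big).
\]
Covering by unit balls and using \eqref{eq:pot2}, we deduce that
\begin{equation}\label{eq:hL2}
\E\fint_{B(x,t)}\big(h-\tilde h(x)\big)^2\leqslant C\,\ell(t)^2\qquad\text{if }t\geqslant1,\ B(x,t)\subset\Sigma_N .
\end{equation}
We prove the bound of (ii) for both models. Fix an even $f\in\Cc(B_1)\cap\Bp$, and take $D$ and $I$ as in Theorem \ref{thm:main} with $r=1$. By assumption $D'=D+B_{\theta R}\subset\Sigma_N$. In view of \eqref{eq:main}, it is enough to show that
\begin{equation}\label{eq:dini}
\sum_{s\in I}s^{\gamma-d}\,\V_D(f_s)\leqslant C .
\end{equation}

\emph{Dimension $2$.} We have $\oX(\tau_xf_s)=-c_d^{-1}\int(h-\tilde h(x))\Delta\tau_xf_s$. Cauchy--Schwarz and \eqref{eq:hL2} give $\V_D(f_s)\leqslant C\ell(s)^2$. This implies \eqref{eq:dini} because $\gamma<2$.

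\emph{Dimension $3$.} Here we use orthogonality between scales. Let $u=(h-\tilde h(x_0))1_{D'}$. For $x\in D$ and $s\in I$, we have $\oX(\tau_xf_s)=-c_d^{-1}(u*\Delta(f_s))(x)$. Plancherel's identity gives
\[
\sum_{s\in I}s^{-2}\int_D\oX(\tau_xf_s)^2dx\leqslant C\int|\hat u(\xi)|^2\sum_{s\in I}|s\xi|^4|\hat f(s\xi)|^2\,d\xi\leqslant C\|u\|_{L^2}^2,
\]
since $I$ is dyadic and $\hat f$ decays rapidly. By \eqref{eq:hL2}, $\E\|u\|_{L^2}^2\leqslant C|D|$. This proves \eqref{eq:dini} for $\gamma\leqslant1$.

Part (i) follows by taking $\theta=1$ and $L=R$, because the periodic gas is stationary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:coul-inf}]
Part (i) follows from the bound on $\V_{B(x_0,L)}(\varphi_R)$ just proved, applied conditionally on $z_N$, and from Lemma \ref{lem:lsc} below.

For (ii), note that $\ell\equiv1$ when $d\geqslant3$. By the portmanteau theorem, \eqref{eq:L1} holds for $\PP$ and every $\phi\in\Cc(\R^d)$. So $\PP$ is locally square integrable, and
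\[
\int|\hat\eta\hat\phi|^2\,d\Sp\leqslant C\|\Delta\phi\|_{L^1}^2 .
\]
Let $\chi\in\Cc(B_1)$ be a radial probability density, and take $\phi=\psi*(\chi-t^{-d}\chi_t)$. By Newton's theorem $\phi$ has compact support, and $\|\Delta\phi\|_{L^1}\leqslant2c_d$. As $t\to\infty$,
\[
\hat\phi(\xi)=c_d\,\frac{\hat\chi(\xi)-\hat\chi(t\xi)}{|\xi|^2}\longrightarrow c_d\,\frac{\hat\chi(\xi)}{|\xi|^2}\quad(\xi\neq0),\qquad\hat\phi(0)=c(t^2-1)\longrightarrow\infty .
\]
Both $\hat\eta$ and $\hat\chi$ are at least $\cos1$ on $B_1$. Fatou's lemma gives $\Sp(\{0\})=0$ and $\int_{B_1}|\xi|^{-4}d\Sp<\infty$. Finally, if $d=4$,
\[
R^{-4}\Var(\PP(B_R))\leqslant C\int\frac{R^4\,\Sp(d\xi)}{(1+R|\xi|)^5}\leqslant C\int\min\big(|\xi|^{-4},R^{-1}|\xi|^{-5}\big)\,\Sp(d\xi),
\]
which tends to $0$ by dominated convergence.
\end{proof}

\section{Local reproducing formula and general transfer principle}\label{sec:proofs}

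Write $\check u(x)=u(-x)$, and likewise for measures. Then $\oX(\tau_xu)=(\check u*\oX)(x)$. The classes $\Bp$ and $\F_\gamma$ are invariant under reflection, so we may work with convolutions.

\subsection{General transfer principle}

This subsection is deterministic. Let $\mu$ be a difference of two locally finite non-negative measures. Let $f\in\Bp$ with $\int f=1$, let $\varphi\in\F_\gamma$, and let $n$ be the least integer with $2n>d+\gamma$. Fix $0<s_0\leqslant R$. The variable $s$ ranges over $\{s_0,s_0/2,s_0/4,\dots\}$.

Put $F_s=s^{-d}f_s$ and $a_s=\delta_0-F_s$. Powers being convolution powers, define
\[
p=\sum_{i=0}^na_{s_0}^i,\qquad q_s=\sum_{i=0}^na_s^i*a_{s/2}^{n-i}.
\]
These measures have total variation at most $C$, and they are supported in $\overline B_{ns_0}$ and $\overline B_{ns}$ respectively. Since $|\hat a_s(\xi)|\leqslant2\min(1,s|\xi|)$,
\begin{equation}\label{eq:q}
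|\hat q_s(\xi)|\leqslant C\min(1,s|\xi|)^n .
\end{equation}
Finally, set
\[
K_s=\varphi_R*q_s,\qquad T_s=K_s*(F_{s/2}-F_s)*\mu,\qquad T_{\rm top}=\varphi_R*p*F_{s_0}*\mu .
\]

\begin{theorem}\label{thm:general}
In $L^2_{\rm loc}(\R^d)$,
\begin{equation}\label{eq:repro}
\varphi_R*\mu=T_{\rm top}+\sum_{s}T_s .
\end{equation}
Let $t>0$, and let $A,A'$ be bounded Borel sets with $A-\supp K_s\subset A'$ for all $s\leqslant t$. Then
\begin{equation}\label{eq:fine}
\int_A\Big|\sum_{s\leqslant t}T_s\Big|^2\leqslant CR^{d-\gamma}\sum_{s\leqslant t}s^{\gamma-d}\int_{A'}|f_s*\mu|^2 .
\end{equation}
If $A'\supset A+\overline B_{R+ns_0}$, then
\begin{equation}\label{eq:general}
\int_A|\varphi_R*\mu|^2\leqslant C\Big(\frac R{s_0}\Big)^{d+\gamma}R^{d-\gamma}\sum_{s}s^{\gamma-d}\int_{A'}|f_s*\mu|^2 .
\end{equation}
The constants depend only on $d,\gamma,\varphi$.
\end{theorem}

\begin{proof}
We have $p*F_{s_0}=\delta_0-a_{s_0}^{n+1}$ and $q_s*(F_{s/2}-F_s)=a_s^{n+1}-a_{s/2}^{n+1}$. So for each scale $s'$ the sum telescopes:
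\[
T_{\rm top}+\sum_{s>s'}T_s=\varphi_R*\mu-a_{s'}^{n+1}*\varphi_R*\mu .
\]
The function $\varphi_R*\mu$ is in $L^2_{\rm loc}$, and $F_{s'}$ is an approximate identity. Hence the last term tends to $0$ in $L^2_{\rm loc}$ as $s'\to0$, which proves \eqref{eq:repro}.

It suffices to prove \eqref{eq:fine} with a finite sum on the left. Let $u_s=1_{A'}\cdot((F_{s/2}-F_s)*\mu)$, so that $T_s=K_s*u_s$ on $A$. Plancherel's identity and Cauchy--Schwarz give
\[
\int_{\R^d}\Big|\sum_sK_s*u_s\Big|^2\leqslant\sup_\xi\Big(\sum_ss^{-d-\gamma}|\hat K_s(\xi)|^2\Big)\sum_ss^{d+\gamma}\|u_s\|_{L^2}^2 .
\]
By \eqref{eq:q} and $2n>d+\gamma$,
\[
\sum_ss^{-d-\gamma}|\hat K_s(\xi)|^2\leqslant\frac{CR^{2d}}{(1+R|\xi|)^{d+\gamma}}\sum_s\frac{\min(1,s|\xi|)^{2n}}{s^{d+\gamma}}\leqslant\frac{CR^{2d}|\xi|^{d+\gamma}}{(1+R|\xi|)^{d+\gamma}}\leqslant CR^{d-\gamma}.
\]
Also $\|u_s\|_{L^2}^2\leqslant Cs^{-2d}\int_{A'}(|f_s*\mu|^2+|f_{s/2}*\mu|^2)$. This proves \eqref{eq:fine}.

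If $A'\supset A+\overline B_{R+ns_0}$, Young's inequality gives $\int_A|T_{\rm top}|^2\leqslant C(R/s_0)^{2d}\int_{A'}|f_{s_0}*\mu|^2$. Together with \eqref{eq:fine} for $t=s_0$, this is \eqref{eq:general}.
\end{proof}

Positivity takes care of the scales below $r$.

\begin{lemma}\label{lem:small}
Let $0<s\leqslant r$, and let $A$ be a bounded Borel set. If $m(B(x,r))\leqslant C_0r^d$ for $x\in A+B_{4r}$, then
\[
\int_A|f_s*\oX|^2\leqslant C(s/r)^d\int_{A+B_{4r}}\big(|f_r*\oX|^2+r^{2d}\big).
\]
\end{lemma}

\begin{proof}
Let $M=\X+m$, so that $|f_s*\oX(x)|\leqslant\|f\|_\infty M(B(x,s))$. For all $y,y'$,
\[
|A\cap B(y,s)\cap B(y',s)|\leqslant(s/r)^d\,|(A+B_r)\cap B(y,2r)\cap B(y',2r)|.
\]
Indeed, if the first set contains a point $x$, the second contains $B(x,r)$. Integrating against $M(dy)M(dy')$ gives
\[
\int_AM(B(x,s))^2dx\leqslant(s/r)^d\int_{A+B_r}M(B(z,2r))^2dz .
\]
Next, $r^dM(B(z,2r))\leqslant\int_{B(z,3r)}f_r*M$. By Cauchy--Schwarz and Fubini, the last integral in the display is at most $C\int_{A+B_{4r}}(f_r*M)^2$. Finally, $f_r*M\leqslant|f_r*\oX|+Cr^d$ on $A+B_{4r}$.
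\end{proof}

\subsection{Proof of Theorem \ref{thm:main} (non-asymptotic)}

Normalize $\int f=1$. Choose $s_0=2^jr$, with $j\in\Z$, in the interval $(\theta R/(2n),\theta R/n]$. Apply \eqref{eq:general} with $\mu=\oX$, $A=B(x_0,L)$ and $A'=B(x_0,L+(1+\theta)R)$. Take expectations and divide by $|A|$. Note that $A'+B_{4r}\subset D$, and that $|D|\leqslant C|A|$ since $L\geqslant\theta R$.

A scale $s\geqslant r$ belongs to $I$ and contributes at most $CR^{d-\gamma}s^{\gamma-d}\V_D(f_s)$. By Lemma \ref{lem:small}, the scales $s<r$ contribute at most
\[
CR^{d-\gamma}\sum_{s<r}s^\gamma r^{-d}\big(\V_D(f_r)+r^{2d}\big)\leqslant CR^{d-\gamma}\big(r^{\gamma-d}\V_D(f_r)+r^{d+\gamma}\big).
\]
This proves \eqref{eq:main}. Then \eqref{eq:main2} follows from $R^{d-\gamma}\sum_{s\in I}s^{\gamma-\alpha}\leqslant CV_{\alpha,\gamma}(R)$. \qed

\subsection{Proof of Theorem \ref{thm:window} (optimal window)}

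In this subsection $s$ ranges over powers of $2$. We use that
\begin{equation}\label{eq:Wsum}
W_\alpha(R,L)\asymp R^{2d-2}L^{1-d}\sum_{1\leqslant s\leqslant L}s^{1-\alpha}.
\end{equation}

\subsubsection{Upper bound}

Normalize $\int f=1$, and take $\varphi=1_{B_1}$, $\gamma=1$, $\mu=\oX$ and $A=B(x_0,L)$. If $R<n$, the claim follows from Theorem \ref{thm:main} with the window $B(x_0,R)$. Otherwise use \eqref{eq:repro}, with $s_0\geqslant1$ the largest power of $2$ not exceeding $R/n$.

The measure $q_s$ has total mass zero. So $K_s$ is bounded by $C$ and supported in the shell $\{y:||y|-R|\leqslant ns\}$, and $\|K_s\|_{L^1}\leqslant CR^{d-1}s$. For $x\in A$, Minkowski's inequality and \eqref{eq:H} give
\[
\Big(\E\Big|T_{\rm top}(x)+\sum_{2L<s\leqslant s_0}T_s(x)\Big|^2\Big)^{1/2}\leqslant CR^{\frac{d-\alpha}2}+CR^{d-1}\sum_{s>2L}s^{1-\frac{d+\alpha}2}\leqslant CR^{d-1}L^{1-\frac{d+\alpha}2},
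\]
because $d+\alpha>2$. The square of the right side is at most $CW_\alpha(R,L)$.

For the remaining scales, apply \eqref{eq:fine} with $t=\min(2L,s_0)$ and
\[
A'=\{y\in B(x_0,3R):\ ||y-x_0|-R|\leqslant(2n+1)L\}.
\]
The set $A'+B_4$ lies in $B(x_0,7R)$ and has volume at most $CR^{d-1}L$. Using \eqref{eq:H} for $s\geqslant1$, and Lemma \ref{lem:small} with $r=1$ for $s<1$, we get
\[
\E\fint_A\Big|\sum_{s\leqslant t}T_s\Big|^2\leqslant CL^{-d}\,R^{d-1}\,R^{d-1}L\sum_{1\leqslant s\leqslant2L}s^{1-\alpha}\leqslant CW_\alpha(R,L).
\]
This proves (i).

\subsubsection{Lower bound}

\paragraph{The process.} Let $k=\lceil\alpha/2\rceil$ and $\nu=\frac{d+\alpha}2-k$. Then $2k\geqslant\alpha$ and $0<\nu<d$. Let $e_1,\dots,e_d$ be the canonical basis, and set
\[
\Lambda=\Z^{d-1}\times2^{k-1}\Z,\qquad\Pi=\prod_{i=0}^{k-1}(\delta_0-\delta_{2^{i-1}e_d}),\qquad\Theta_s=(\delta_0-\delta_{se_1})^d,
\]
where products are convolutions. The measure $\Pi$ puts the Prouhet--Thue--Morse signs $\pm1$ on the points $je_d/2$, $0\leqslant j<2^k$. The translates of its support by $\Lambda$ partition $\Lambda'=\Z^{d-1}\times\frac12\Z$.

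For $1\leqslant s\leqslant L$, let $w_s:\R^d\to[-1,1]$ be Borel functions, to be chosen later, and let $\epsilon_s$ be independent uniform signs. Put
\[
v=c_0\sum_{1\leqslant s\leqslant L}\epsilon_s\,s^{-\nu}\,\Theta_s*w_s,
\]
where $c_0=c_0(d,\alpha)>0$ is small enough that $|v|\leqslant1$. Let $U$ be uniform on a fundamental cell of $\Lambda$, independent of the $\epsilon_s$. Given $U$ and the $\epsilon_s$, let $(\sigma_z)_{z\in\Lambda+U}$ be independent signs with means $v(z)$. Define
\[
\X=\frac12\sum_{z\in\Lambda+U}\delta_z*\big(|\Pi|+\sigma_z\Pi\big).
\]
This is a random subset of $\Lambda'+U$. Averaging over $\sigma$ and $U$ gives
\begin{equation}\label{eq:cond}
\E[\X\mid(\epsilon_s)]=(1+2^{-k}\Pi*v)\,\Leb ,
\end{equation}
and in particular $\E\X=\Leb$.

\paragraph{Smooth statistics.} Let $f\in\Cc(B_1)$, $t\geqslant1$ and $u=\tau_xf_t$. The function $G=\check\Pi*u$ is a $k$-th order difference of $u$. It is supported in a ball of radius $Ct$, and $|\partial_1^jG|\leqslant Ct^{-k-j}$ for $0\leqslant j\leqslant d$. We decompose
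\[
\oX(u)=\Big(\frac12\sum_{z\in\Lambda'+U}u(z)-\int u\Big)+\frac12\sum_{z\in\Lambda+U}(\sigma_z-v(z))G(z)+\frac12\sum_{z\in\Lambda+U}v(z)G(z).
\]
By Poisson summation, the first term decays faster than any power of $t$, uniformly in $x$ and $U$. By conditional independence, the second term has second moment at most $Ct^{d-2k}\leqslant Ct^{d-\alpha}$. In the third term we sum by parts, which is possible since $se_1\in\Lambda$:
\[
\Big|\sum_z(\Theta_s*w_s)(z)G(z)\Big|\leqslant\sum_z|\check\Theta_s*G(z)|\leqslant Ct^{d-k}\min(1,s/t)^d .
\]
So the third term is at most $Ct^{d-k}\sum_ss^{-\nu}\min(1,s/t)^d\leqslant Ct^{d-k-\nu}=Ct^{(d-\alpha)/2}$ in absolute value. Hence \eqref{eq:H} holds, with a constant independent of $R$, $L$ and the $w_s$.

\paragraph{Number variance.} Let $\Psi_s=1_{B_R}*\Pi*\Theta_s$. The variance dominates the variance of the conditional expectation, so \eqref{eq:cond} gives
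\[
\Var\big(\X(B(x,R))\big)\geqslant c\sum_{1\leqslant s\leqslant L}s^{-2\nu}(\Psi_s*w_s)(x)^2 .
\]
By \eqref{eq:Wsum}, it remains to choose each $w_s$ so that
\begin{equation}\label{eq:goal}
\fint_{B_L}(\Psi_s*w_s)^2\geqslant cR^{2d-2}L^{1-d}s^{d+1-2k}.
\end{equation}

Fix $s$ and a non-zero $\chi\in\Cc(B_{1/4})$ with $0\leqslant\chi\leqslant1$. Let $\zeta=\check\Psi_s*\chi_s$. The function $\check\Pi*\check\Theta_s*\chi_s$ has integral zero, is supported in $B_{Cs}$ and is bounded by $Cs^{-k}$. Therefore
\begin{equation}\label{eq:zeta-up}
|\zeta(y)|\leqslant Cs^{d-k}\,{\bf 1}\{||y|-R|\leqslant Cs\}.
\end{equation}
On the sector $\{\xi:2^{-k-1}\leqslant s|\xi|\leqslant2^{-k},\ \min(\xi_1,\xi_d)\geqslant|\xi|/2\}$ we have $|\hat\Pi\,\hat\Theta_s\,\widehat{\chi_s}|\geqslant cs^{d-k}$. Plancherel's identity and \eqref{eq:bessel} give, with $T=2^{-k}R/s\geqslant2^{-k}$,
\begin{equation}\label{eq:zeta-low}
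\|\zeta\|_{L^2}^2\geqslant cs^{2(d-k)}R^d\int_{T/2}^TJ_{d/2}(t)^2\frac{dt}t\geqslant cs^{2(d-k)}R^{d-1}s .
\end{equation}
Here the integral is at least $c/T$. For large $T$ this follows from the asymptotics of $J_{d/2}$, and for bounded $T$ from continuity and positivity.

Let $\mathcal Y=s\Z^d\cap B_{L/2}$, so that $\#\mathcal Y\asymp(L/s)^d$, and let $\Gamma=(\sum_{y\in\mathcal Y}(\tau_y\zeta)^2)^{1/2}$. A sphere meets $B_{CL}$ in a set of area $O(L^{d-1})$. So at most $C(L/s)^{d-1}$ points of $\mathcal Y$ lie within distance $Cs$ of a given sphere of radius $R$. By \eqref{eq:zeta-up}, $\Gamma\leqslant Cs^{d-k}(L/s)^{(d-1)/2}$, and then \eqref{eq:zeta-low} gives
\[
\int\Gamma\geqslant\frac{\#\mathcal Y\,\|\zeta\|_{L^2}^2}{\sup\Gamma}\geqslant cR^{d-1}s^{d+1-k}(L/s)^{(d+1)/2}.
\]
By Khintchine's inequality, there are deterministic signs for which $b=\sum_{y\in\mathcal Y}\pm\tau_y\chi_s$ satisfies $\|\check\Psi_s*b\|_{L^1}\geqslant c\int\Gamma$. The terms of $b$ have disjoint supports in $B_L$, so $|b|\leqslant1_{B_L}$. Choose $w_s=\operatorname{sign}(\check\Psi_s*b)$. Then
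\[
\int_{B_L}|\Psi_s*w_s|\geqslant\int b\,(\Psi_s*w_s)=\|\check\Psi_s*b\|_{L^1}\geqslant cR^{d-1}s^{d+1-k}(L/s)^{(d+1)/2}.
\]
Dividing by $|B_L|$ and applying Cauchy--Schwarz gives \eqref{eq:goal}. This proves (ii). \qed

\subsection{Proof of Theorem \ref{thm:asymp} (asymptotic)}

For fixed $x_0,R,L$ and large $N$, Theorem \ref{thm:main} applies to $\X_N$ with $r=\theta=1$. The next lemma passes the bound to the limit.

\begin{lemma}\label{lem:lsc}
Suppose that $\X_N\to\PP$ in law for the vague topology. For an open ball $A$ and $u\in L^2(\R^d)$ with compact support,
\[
\E\int_A\overline{\PP}(\tau_xu)^2dx\leqslant\liminf_N\E\int_A\oX_N(\tau_xu)^2dx .
\]
\end{lemma}

\begin{proof}
By duality, $\int_A\oX(\tau_xu)^2dx=\sup_b\oX(b*u)^2$, where $b$ ranges over continuous functions with compact support in $A$ and $\|b\|_{L^2}\leqslant1$. Each $b*u$ is continuous with compact support. So this integral is a non-negative, vaguely lower semicontinuous function of $\X$, and the portmanteau theorem applies.
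\end{proof}

\end{document}
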